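\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm,fullpage}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Y}{\mathbf Y}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}

\begin{document}

\title{On ratios of Petersson norms and period relations for almost all fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for almost all pairs of elliptic curves over $\Q$, ordered by height, the ratio of the Petersson norms of the associated newforms is irrational. More generally, in any smooth projective family over an open subset of affine space over $\Q$, every polynomial relation of bounded degree among the periods of almost every rational fibre is invariant under monodromy. This gives Grothendieck's period conjecture in bounded degree for almost all elliptic curves, odd degree hyperelliptic curves and odd dimensional hypersurfaces. The coefficients of the relations are unrestricted, and the number of exceptions is bounded with a power saving.
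\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Automorphic forms that are related by functoriality tend to have algebraically related Petersson norms. For instance, let $F$ be a Yoshida lift of two newforms $f$ and $g$ of weights $2k\ge 12$ and $2$, with all Fourier coefficients in a CM field. Saha~\cite{saha} proved that $\pi^2\langle F,F\rangle/\langle f,f\rangle$ is algebraic. Many other period relations are now known, in connection with Deligne's conjecture on critical $L$-values; see Chen~\cite{chen} and Grobner--Harris--Lin~\cite{ghl}.

As Saha points out, his theorem produces eigenforms with different Hecke eigenvalues whose Petersson norms have an algebraic ratio: one keeps $f$ and changes $g$. This raises the converse question. Can such a relation hold without a reason? Grothendieck's period conjecture predicts that it cannot, since every polynomial relation among periods should be of motivic origin.

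The converse is already hard for the newforms attached to elliptic curves over $\Q$. The \emph{linear} relations among periods of curves are completely understood~\cite{hw}, but a Petersson norm is a product of two periods. Chudnovsky~\cite{chud} proved that two of the four periods and quasi-periods of an elliptic curve are algebraically independent. Without complex multiplication, this does not exclude any given quadratic relation.

Relations of higher degree are accessible to the $G$-function method of Siegel, Bombieri~\cite{bombieri} and Andr\'e~\cite{andre}. It applies to those members of a family that lie very close to a fixed point of the base, in terms of their height. The work closest to ours is that of Baldi, Binyamini and Urbanik~\cite[Section 2.2]{bbu} on relations of bounded degree in families. They show, for example, that in certain one-parameter families of hyperelliptic curves there is no unexpected relation of a given degree for a density one set of positive integer parameters~\cite[Corollary 2.7]{bbu}. Integer parameters tend to the point at infinity, and they have density zero among the rational parameters.

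In this paper we treat a typical rational fibre, which is close to no special point.

\subsection{A brief overview of period relations}
Let $U$ be a non-empty open subset of the affine space $\mathbb A^n$ over $\Q$, let $\mathcal X\to U$ be a smooth projective morphism, and fix a cohomological degree $j$. For $t\in U(\Q)$, choose $\Q$-bases $(\omega_a)$ of $H^j_{\rm dR}(\mathcal X_t)$ and $(\gamma_b)$ of $H_j(\mathcal X_t(\C),\Q)$. The period matrix of the fibre is
$$P(t)=\Big(\int_{\gamma_b}\omega_a\Big)_{a,b}.$$
Analytic continuation along a loop in $U(\C)$ multiplies $P(t)$ on the right by a rational matrix. Let $G$ be the Zariski closure, over $\C$, of the group of these monodromy matrices.

A relation that holds identically in the family holds on the whole coset $P(t)G$. We wish to show that there are usually no others. In order to compare different fibres, we allow the relations to involve some auxiliary complex numbers.

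\begin{definition}\label{d:exc}
Let $D$ be a positive integer and $\theta\in\C^\nu$, where $\nu\ge0$. A point $t\in U(\Q)$ is \emph{$(D,\theta)$-exceptional} if there is a polynomial $Q$ with rational coefficients, of total degree at most $D$, such that
$$Q(P(t),\theta)=0,\qquad Q(P(t)g,\theta)\neq0\ \text{ for some }g\in G.$$
When $\nu=0$ we say that $t$ is $D$-exceptional.
\end{definition}

This does not depend on the two bases. The polynomial $Q$ may vary with $t$, and no bound is placed on its coefficients.

\subsection{The main result}
Fix positive integers $w_1,\ldots,w_n$. For a positive integer $N$, put
$$\B_N=\big\{(a_1N^{-w_1},\ldots,a_nN^{-w_n}) : a_i\in\Z,\ |a_i|\le N^{w_i}\big\}.$$

\begin{theorem}\label{t:main}
There is a constant $C$, depending only on the family, on $j$, on the $w_i$ and on $\nu$, with the following property. For all $N\ge1$, $D\ge2$ and $\theta\in\C^\nu$, the number of $(D,\theta)$-exceptional points in $\B_N$ is at most
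$$2N^{-D^{-C}}\,\#\B_N .$$
\end{theorem}

For fixed $D$ this is a power saving. The proportion still tends to zero if $D$ is as large as $(\log N)^{1/(2C)}$. Taking all $w_i=1$, using the standard charts of $\mathbb P^n$ and summing over $N$, we find that only $O(H^{n+1-D^{-C}})$ of the rational points of height at most $H$ are exceptional.

We now return to Petersson norms. Let $\E(X)$ be the set of elliptic curves $y^2=x^3+Ax+B$, where $A,B\in\Z$, $\max(4|A|^3,27B^2)\le X$, and no prime $p$ satisfies both $p^4\mid A$ and $p^6\mid B$. Let $f_E$ be the normalized newform attached to $E$, of level $N_E$. As in~\cite{saha}, we put
$$\langle f_E,f_E\rangle=\frac1{\mathrm{vol}(\Gamma_0(N_E)\backslash\mathbb H)}\int_{\Gamma_0(N_E)\backslash\mathbb H}|f_E(z)|^2\,dx\,dy.$$
We call finitely many complex numbers \emph{independent up to degree $D$} if no non-zero polynomial over $\Q$ of degree at most $D$ vanishes at them.

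\begin{theorem}\label{t:pet}
Let $k\ge1$. There is a constant $C=C(k)$ such that the following statements hold uniformly for $D\ge2$.
\begin{enumerate}
\item For all but a proportion $O_k(X^{-D^{-C}})$ of the tuples $(E_1,\ldots,E_k)\in\E(X)^k$, the numbers
$$\pi,\ \langle f_{E_1},f_{E_1}\rangle,\ \ldots,\ \langle f_{E_k},f_{E_k}\rangle$$
are independent up to degree $D$.
\item For each $c\in\C^\times$, the proportion of $E\in\E(X)$ for which $c\langle f_E,f_E\rangle$ is algebraic of degree at most $D$ is $O(X^{-D^{-C}})$, uniformly in $c$.
\end{enumerate}
\end{theorem}

In particular, $\langle f_E,f_E\rangle/\langle f_{E'},f_{E'}\rangle$ is irrational for almost all pairs $(E,E')$. So is the critical value $L(2,\mathrm{Sym}^2E)$ for almost all $E$ (Corollary~\ref{c:L}). The consequences for Grothendieck's conjecture are Corollaries~\ref{c:sp} and~\ref{c:ell}.

Here is the idea of the proof. After passing to monomials, a relation says that a fixed horizontal vector $e$, in a local system of rank $u$, lies in a hyperplane of arithmetic origin. One hyperplane is too little for a transcendence argument. We therefore take the tensor product of $m$ translates of the system, chosen so that there are many points at which all $m$ factors satisfy a relation. A typical basis tensor has about $m/u$ factors equal to $e$, whereas in the product of the hyperplanes it has about $m/(u-1)$. Thus a single horizontal subspace, of exponentially small relative dimension, contains almost all of each product of hyperplanes. We construct integral polynomial sections that are very small on this subspace. Integrality forces them to degenerate to high order at many of the points, and a Wronskian shows that this is impossible. The degree of the sections tends to infinity at the very end, which is why the coefficients of the relations play no role.

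\subsection{Further remarks}
Several ingredients have a long history. The law of large numbers in tensor powers, combined with the choice of a destabilizing subspace, is modelled on Faltings and W\"ustholz~\cite{fw}. Auxiliary functions that are small on a disc were used by Waldschmidt~\cite{wald}, and counting rational points on short arcs goes back to Bombieri and Pila~\cite{bp}. The Wronskian argument belongs to the method of Siegel and Shidlovsky. The translates are found by the counting argument of K\H{o}v\'ari, S\'os and Tur\'an~\cite{kst}.

Our results have three limitations. The degree $D$ is restricted, so we do not prove that any Petersson norm is transcendental. The method does not decide whether a prescribed curve is exceptional. It also says nothing about ratios of Petersson norms of two newforms of weight greater than $2$, whose motives do not move in families. Exceptions do occur: the quadratic twists of a fixed curve have rationally proportional Petersson norms, so in Theorem~\ref{t:pet}(2) one cannot save more than a power of $X$.

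\section{Notations and some basic results for differential systems}

\subsection{Notations}
Elements of $\C^r$ are columns, and rows are regarded as linear forms on them. We use the standard Hermitian norm. The group $\Aut(\C)$ acts on vectors entrywise and on polynomials through their coefficients. A subspace of $\C^r$ is \emph{defined over $\Q$} if it has a basis in $\Q^r$. This holds if and only if it is preserved by $\Aut(\C)$; see~\cite[Section 3.4]{saha}.

\begin{lemma}\label{l:hull}
Let $\Theta\subset\C$ be a $\Q$-subspace of finite dimension $b$. There are $\sigma_1,\ldots,\sigma_b\in\Aut(\C)$ such that, for every subspace $H\subset\C^r$ spanned by vectors with entries in $\Theta$, the space $\sum_i\sigma_i(H)$ is defined over $\Q$ and contains $H$.
\end{lemma}

\begin{proof}
Let $c_1,\ldots,c_b$ be a basis of $\Theta$. The span of the conjugates of $(c_1,\ldots,c_b)$ is defined over $\Q$ and lies in no rational hyperplane, so it is $\C^b$. Choose the $\sigma_i$ so that the matrix $(\sigma_i(c_l))$ is invertible. If $y=\sum_lc_ly_l$ with $y_l\in\Q^r$, then the vectors $\sigma_i(y)$ have the same span as the $y_l$.
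\end{proof}

\subsection{Stable subspaces}
Consider a system $Y'=AY$ with $A\in M_r(\Q(x))$, all of whose singularities on $\mathbb P^1$ are regular. Let $\Sigma\subset\C$ be a finite set containing the poles of $A$. Let $Y$ be an invertible solution on a disc $\mathbb D$ centred at $0$ and disjoint from $\Sigma$. Continuation along a loop replaces $Y$ by $Y\gamma$, and these matrices $\gamma$ form the monodromy group. A subspace of $\C^r$ is called \emph{stable} if this group preserves it.

\begin{lemma}\label{l:stable}
Let $K$ be a stable subspace.
\begin{enumerate}
\item There is a matrix $B$ over $\C[x]$ whose columns form a basis of $Y(x)K$ for every $x\in\mathbb D$.
\item For each $\sigma\in\Aut(\C)$ there is a stable subspace ${}^\sigma\!K$ such that
$$Y(\xi)\,{}^\sigma\!K=\sigma(Y(\xi)K)\qquad\text{for all }\xi\in\mathbb D\cap\Q.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Along any loop, the Pl\"ucker coordinates of $Y(x)K$ are multiplied by a common scalar. They have moderate growth, so near a singular point they are meromorphic up to a common power of the local parameter. Their ratios are therefore rational functions. Thus $x\mapsto Y(x)K$ extends to a subbundle of the trivial algebraic bundle on the affine line. This subbundle is free, which gives $B$.

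Since $Y^{-1}B$ has constant column span, we have $B'-AB=BZ$ for a matrix $Z$ over $\C(x)$. Applying $\sigma$, which fixes $A$, gives
$$(Y^{-1}\sigma(B))'=Y^{-1}\sigma(B)\sigma(Z).$$
So $Y^{-1}\sigma(B)$ has constant column span, and we call this span ${}^\sigma\!K$. It is stable because $\sigma(B)$ is single valued.
\end{proof}

This defines an action of $\Aut(\C)$ on the stable subspaces, which preserves dimensions and inclusions. We call $K$ \emph{rational} if it is fixed by this action. Equivalently, $Y(\xi)K$ is defined over $\Q$ for one, and hence for every, $\xi\in\mathbb D\cap\Q$.

\subsection{Gauss--Manin systems}\label{s:gm}
Return to the family $\mathcal X\to U$. Shrinking $U$ does not change the monodromy group, and it removes only a proportion $O(1/N)$ of $\B_N$. We may therefore assume that the relative de Rham cohomology has a basis over $U$, and that $U=\{\Delta\ne0\}$ for a non-constant $\Delta\in\Z[t_1,\ldots,t_n]$. Then $P(t)$ is a multivalued holomorphic function. Replacing $\Delta$ by an integer multiple of one of its powers, we arrange that every $\Delta(\partial P/\partial t_i)P^{-1}$ has entries in $\Z[t]$.

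Fix $v\in\Z^n$ at which the homogeneous part of $\Delta$ of top degree does not vanish. Let $\partial_v$ be the derivative in the direction $v$, and put $A_l=(\partial_v^lP)P^{-1}/l!$. The recursion $(l+1)A_{l+1}=\partial_vA_l+A_lA_1$ shows that $\Delta^lA_l$ is a polynomial matrix of degree $O(l)$. We need two known properties of these systems.

\begin{proposition}\label{p:gm}
The restriction of the Gauss--Manin system to any line meeting $U$ has regular singularities. Moreover, there are a constant $C_0$ and integers $1\le q_k\le C_0^k$ such that $q_k\Delta^lA_l$ has entries in $\Z[t]$ for $0\le l\le k$.
\end{proposition}

The first assertion is the regularity theorem~\cite[II.7]{deligne}. The second is Galochkin's condition. For one variable, see~\cite[Chapters IV and V]{andre}. For several variables, Gauss--Manin connections are $G$-connections by~\cite{ab}, and $G$-connections have finite size by~\cite{dv}; this is the stated bound.

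We also record a standard fact of Zariski and van Kampen.

\begin{lemma}\label{l:line}
There is a non-zero polynomial $\Delta_1$ such that, whenever $\Delta_1(t_0)\ne0$, the fundamental group of $(t_0+\C v)\cap U(\C)$ maps onto that of $U(\C)$.
\end{lemma}

\begin{proof}
Project $\C^n$ to $\C^{n-1}$ along $v$. The squarefree part of $\Delta$ has constant leading coefficient along the fibres; let $\Delta_1$ be its discriminant. Over $\{\Delta_1\ne0\}$ the projection of $U(\C)$ is a fibre bundle, and the fundamental group of its total space maps onto $\pi_1(U(\C))$. The roots in the fibres are locally bounded, so $U(\C)\to\C^{n-1}$ has a continuous section. The fundamental group of the total space is generated by that of a fibre and by loops in this section. The latter are trivial in $U(\C)$, since $\C^{n-1}$ is contractible.
\end{proof}

\section{Linear relations in short intervals}\label{s:short}

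\subsection{The statement}
Let $\rho\ge2$ and $r,s,\beta\ge1$ be integers. Let $Y'=AY$ be a system of rank $r$ over $\Q(x)$ with regular singularities, and let $\Sigma$ be a finite set containing the poles of $A$. We normalize $Y$ by $Y(0)=I$, and write $\Gamma$ for its monodromy group. We make two assumptions.
\begin{enumerate}
\item[(a)] The set $\Sigma$ does not meet the disc $|x|\le2\rho^3$.
\item[(b)] For all integers $1\le\xi\le\rho$ and $k\ge1$, the rational matrices $Y^{(l)}(\xi)Y(\xi)^{-1}/l!$ with $0\le l\le k$ have a common denominator at most $\rho^{\beta k}$.
\end{enumerate}
Let $e\in\Q^r$, and let $\Theta\subset\C$ be a $\Q$-subspace of dimension at most $s$. Let $S$ be the set of integers $1\le\xi\le\rho$ for which there is a row $c$ with entries in $\Theta$ such that
\begin{equation}\label{e:S}
cY(\xi)e=0,\qquad cY(\xi)\gamma e\ne0\ \text{ for some }\gamma\in\Gamma.
\end{equation}
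Finally, put
$$\ell=(100\,r^5s\beta)^2,\qquad m=16r^4\ell .$$

\begin{theorem}\label{t:short}
We have $\#S\le4r^2\rho^{1-1/m}+2m(\#\Sigma)^2$.
\end{theorem}

For the rest of this section we assume that the inequality fails. Let $V$ be the span of $\Gamma e$, and put $u=\dim V$. Since $S$ is non-empty, $2\le u\le r$. The space $V$ is rational, because each ${}^\sigma V$ is stable and contains $e$.

We use the abbreviations
$$R=2^\ell,\qquad \mu=r^m,\qquad b=(m+1)^s,\qquad J=17r^5 .$$
They satisfy
\begin{equation}\label{e:num}
4\le R\le\mu,\qquad R\mu\le R^J,\qquad 4b\le R^{1/J},\qquad b(\beta m+5)<R^2 .
\end{equation}
Indeed, $\mu\le2^{rm}=R^{16r^5}$. Next, $m+1\le\ell^2$, so $\log_2(4b)\le3s\sqrt\ell\le\ell/J$. Lastly, $b<R$ and $\beta m+5\le\ell^3<R$.

\subsection{Translates and tensor products}

\begin{lemma}\label{l:sumset}
There are integers $a_1,\ldots,a_m$ with $|a_i|<\rho$, and a set $\Xi\subset S$ with $\#\Xi\ge2\mu^2$, such that $\Xi+a_i\subset S$ for all $i$ and the sets $\Sigma-a_i$ are pairwise disjoint.
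\end{lemma}

\begin{proof}
Choose $x_1,\ldots,x_m\in S$ successively, so that $x_i-x_{i'}\notin\Sigma-\Sigma$ for $i\neq i'$. At each step at most $m(\#\Sigma)^2\le\#S/2$ values are excluded, so there are at least $(\#S/2)^m$ such tuples. The tuple of differences $a_i=x_i-x_1$ takes at most $(2\rho)^{m-1}$ values. One of these occurs for at least
$$2\rho\Big(\frac{\#S}{4\rho}\Big)^m\ge2r^{2m}$$
values of $x_1$, and we take $\Xi$ to be the set of those values.
\end{proof}

Put
$$\Y(x)=Y(x+a_1)\otimes\cdots\otimes Y(x+a_m).$$
This is an invertible solution of a system of rank $\mu$ over $\Q(x)$ with regular singularities, and it is holomorphic on $|x|\le\rho^3$. Its monodromy group consists of \emph{all} the matrices $\gamma_1\otimes\cdots\otimes\gamma_m$ with $\gamma_i\in\Gamma$. Indeed, a loop that goes out to a point of $\Sigma-a_i$, circles it and returns along the same path acts only on the $i$th factor, and such loops generate $\Gamma$ in that factor. From now on, the words stable and rational refer to $\Y$. In particular, $V^{\otimes m}$ is stable and rational.

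Let $\xi\in\Xi$. For each $i$, choose a row $c$ as in~\eqref{e:S} at the point $\xi+a_i$, and let $H_{\xi,i}$ be the kernel of $cY(\xi+a_i)$ on $V$. It is a hyperplane of $V$ containing $e$. Put
$$H_\xi=H_{\xi,1}\otimes\cdots\otimes H_{\xi,m},\qquad h=\dim H_\xi=(u-1)^m .$$
Let $T\subset V^{\otimes m}$ be the span of the pure tensors that have at least
$$m_0=\frac m2\Big(\frac1u+\frac1{u-1}\Big)$$
factors equal to $e$. The next lemma says that $T$ contains almost all of each $H_\xi$, and almost none of any stable subspace.

\begin{lemma}\label{l:conc}
\begin{enumerate}
\item For every $\xi\in\Xi$, we have $\dim(H_\xi\cap T)\ge(1-R^{-8})h$.
\item For every stable $K\subset V^{\otimes m}$, we have $\dim(K\cap T)\le R^{-8}\dim K$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Hoeffding's inequality~\cite{hoeff}, a binomial variable with $m$ trials deviates from its mean by at least $\epsilon m$, in a given direction, with probability at most $\exp(-2\epsilon^2m)$. The number $m_0$ differs from both $m/u$ and $m/(u-1)$ by at least $m/(2r^2)$. For $\epsilon=1/(2r^2)$ the bound is $\exp(-8\ell)\le R^{-8}$.

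For (1), choose a basis of each $H_{\xi,i}$ containing $e$. In a random tensor of the resulting basis of $H_\xi$, the number of factors equal to $e$ is binomial with mean $m/(u-1)$. Hence all but a proportion at most $R^{-8}$ of these tensors lie in $T$.

For (2), choose a basis of $V$ of the form $\gamma_1e,\ldots,\gamma_ue$ with $\gamma_i\in\Gamma$. It gives a basis of $V^{\otimes m}$ indexed by $\{1,\ldots,u\}^m$. Choose a set $I$ of $\dim K$ indices such that the projection onto these coordinates is injective on $K$. For an index $\mathbf p=(p_1,\ldots,p_m)$, the space
$$T_{\mathbf p}=(\gamma_{p_1}\otimes\cdots\otimes\gamma_{p_m})T$$
is spanned by the basis tensors whose indices agree with $\mathbf p$ in at least $m_0$ places. As $K$ is stable,
$$\dim(K\cap T)=\dim(K\cap T_{\mathbf p})\le\#\{\mathbf q\in I:\mathbf q\text{ agrees with }\mathbf p\text{ in at least }m_0\text{ places}\}.$$
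Now average over $\mathbf p$. For fixed $\mathbf q$, the number of agreements is binomial with mean $m/u$, so the average is at most $R^{-8}\#I$.
\end{proof}

\subsection{The choice of a stable subspace}
The system $\Y$ may be reducible, and our auxiliary functions may all vanish on a small stable subspace. We must make sure that such a subspace misses a definite part of the spaces $H_\xi$. For a stable $K\subset V^{\otimes m}$, put
$$\delta(K)=\frac1{\#\Xi}\sum_{\xi\in\Xi}\dim\big(H_\xi/(H_\xi\cap K)\big).$$

\begin{proposition}\label{p:K}
There is a rational stable subspace $K\subset V^{\otimes m}$ such that every stable subspace $K'\subset K$ with $\dim K'\le(\dim K)/R$, rational or not, satisfies
$$\delta(K')\ge\delta(K)+2h/R .$$
\end{proposition}

\begin{proof}
The space $Y(\xi+a_i)V$ has a basis $\epsilon_1,\ldots,\epsilon_u$ in $\Q^r$. The row defining $H_{\xi,i}$ takes values $c_1,\ldots,c_u\in\Theta$ on this basis, and we may assume that $c_1\ne0$. The vectors $c_1\epsilon_l-c_l\epsilon_1$ span $Y(\xi+a_i)H_{\xi,i}$. It follows that $\Y(\xi)H_\xi$ is spanned by vectors whose entries lie in the $\Q$-span of the products of $m$ elements of $\Theta$. That span is independent of $\xi$ and has dimension at most $b$. Let $\sigma_i$ be the automorphisms attached to it by Lemma~\ref{l:hull}, and define $\widetilde H_\xi$ by
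$$\Y(\xi)\widetilde H_\xi=\sum_i\sigma_i\big(\Y(\xi)H_\xi\big).$$
Then $\Y(\xi)\widetilde H_\xi$ is defined over $\Q$, and
\begin{equation}\label{e:hull}
H_\xi\subset\widetilde H_\xi\subset V^{\otimes m},\qquad \dim\widetilde H_\xi\le bh .
\end{equation}

Define $\widetilde\delta$ in the same way as $\delta$, using $\widetilde H_\xi$ in place of $H_\xi$. Then $\delta\le\widetilde\delta$, and $\widetilde\delta({}^\sigma\!K)=\widetilde\delta(K)$ for all $\sigma$. For $\tau>0$ put
$$g(\tau)=\min_K\big(\widetilde\delta(K)+\tau\dim K\big),$$
where $K$ runs over all stable subspaces of $V^{\otimes m}$. Since
$$\widetilde\delta(K_1+K_2)+\widetilde\delta(K_1\cap K_2)\le\widetilde\delta(K_1)+\widetilde\delta(K_2),$$
the intersection of two minimizers is a minimizer. So there is a unique smallest minimizer $K_\tau$, and by uniqueness it is rational.

The function $g$ is the minimum of finitely many non-decreasing affine functions. We have $g(\tau)\le\mu\tau$ for all $\tau$, and $g(\tau)\ge h$ for $\tau\ge1$. Choose $\tau_0$ with $g(\tau_0)=h/R$. Then $\tau_0\ge1/(R\mu)\ge R^{-J}$, so $g(R^J\tau_0)\ge Rg(\tau_0)$. By~\eqref{e:num}, one of the numbers $\tau=R^i\tau_0$ with $0\le i<J$ satisfies
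$$g(R\tau)\ge4b\,g(\tau),\qquad g(\tau)\ge h/R.$$

We take $K=K_\tau$. Given $K'$ as in the statement, put $K''=\sum_i{}^{\sigma_i}\!K'$. Then $\dim K''\le b\dim K'$ and $\widetilde\delta(K'')\le b\,\delta(K')$. Also $R\tau\dim K'\le\tau\dim K\le g(\tau)$. Hence
$$4b\,g(\tau)\le g(R\tau)\le b\big(\delta(K')+R\tau\dim K'\big)\le b\big(\delta(K')+g(\tau)\big).$$
Thus $\delta(K')\ge3g(\tau)$, whereas $\delta(K)\le g(\tau)$.
\end{proof}

We fix this $K$. Taking $K'=0$ shows that $K\ne0$.

\subsection{The auxiliary functions}
Let $d$ be a large integer and put $M=R^3d$. In the rest of this section, constants may depend on all the choices made so far, but not on $d$.

\begin{definition}
A row $\Phi\in\Z[x]^\mu$ is \emph{admissible} if its entries have degree less than $d$ and coefficients of absolute value at most $\rho^d$, and
$$|\Phi(x)\Y(x)y|\le\rho^{5d-M}\|y\|\qquad\text{for all }y\in K\cap T\text{ and }|x|\le\rho^2.$$
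\end{definition}

The conditions on the degree and the coefficients alone imply, for a constant $C_1$, that
\begin{equation}\label{e:big}
\|\Phi(x)\Y(x)\|\le C_1d\rho^{4d}\le\rho^{5d}\qquad(|x|\le\rho^3).
\end{equation}
Let $K_d$ be the space of all $y\in K$ such that $\Phi\Y y$ vanishes identically for every admissible $\Phi$. By analytic continuation, $K_d$ is stable.

\begin{lemma}\label{l:aux}
For large $d$, we have $\dim K_d\le(\dim K)/R$.
\end{lemma}

\begin{proof}
Suppose not. Choose a set $I$ of $\dim K_d$ coordinates of $\C^\mu$ onto which $\Y(0)K_d$ projects isomorphically. The same then holds for $\Y(x)K_d$ when $x$ is near $0$. So a non-zero polynomial row supported on $I$ cannot annihilate $\Y K_d$ identically. We obtain a contradiction by constructing such a row that is admissible.

There are more than $\rho^{d^2\#I}$ rows supported on $I$ that have degree less than $d$ and integer coefficients in $[0,\rho^d]$. Fix an orthonormal basis $(y_i)$ of $K\cap T$, and for each of these rows write
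$$\Phi(x)\Y(x)y_i=C_1d\rho^{4d}\sum_{l\ge0}c_{il}\,(x/\rho^3)^l .$$
By~\eqref{e:big} and Cauchy's inequality, $|c_{il}|\le1$. Cover the unit disc by $4\rho^{2M}\le\rho^{4M}$ squares of side $\rho^{-M}$. Sort the rows according to the squares containing their coefficients $c_{il}$ with $l<M$. There are at most $\rho^{4M^2\dim(K\cap T)}$ classes, and Lemma~\ref{l:conc}(2) gives
$$4M^2\dim(K\cap T)\le4R^{-2}d^2\dim K<d^2\#I .$$
So two different rows lie in the same class. Their difference satisfies the bounds on the degree and the coefficients. It has $|c_{il}|\le2\rho^{-M}$ for $l<M$ and $|c_{il}|\le1$ for all $l$. Therefore
$$|\Phi(x)\Y(x)y_i|\le6C_1d\rho^{4d-M}\qquad(|x|\le\rho^2),$$
and this difference is admissible when $d$ is large.
\end{proof}

Call $\xi\in\Xi$ \emph{good} for $d$ if the linear forms $(\Phi\Y)^{(l)}(\xi)$, with $\Phi$ admissible and $0\le l\le d$, have common kernel exactly $K_d$ on $K$.

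\begin{lemma}\label{l:zero}
For large $d$, at most $\mu$ points of $\Xi$ are not good.
\end{lemma}

\begin{proof}
Put $p=\dim(K/K_d)$. Over the field of meromorphic functions on the disc, consider the span of the derivatives of order at most $l$ of the $K^*$-valued functions $\Phi\Y|_K$, with $\Phi$ admissible. These spans increase strictly until they become closed under differentiation, which happens for some $l<\mu$. A subspace closed under differentiation has a constant basis, as one sees from its reduced echelon form. The final span is therefore generated by the annihilator of $K_d$, and has dimension $p$.

Choose $p$ independent functions $(\Phi_i\Y)^{(l_i)}|_K$ with $l_i<\mu$. Let $\Delta_0(x)$ be a common denominator of the entries of $\Y'\Y^{-1}$. The rows
$$\Psi_i=\Delta_0^{\,l_i}\,(\Phi_i\Y)^{(l_i)}\,\Y^{-1}$$
are polynomials of degree at most $d+O(1)$. Let $B$ be the matrix attached to $K$ by Lemma~\ref{l:stable}. The matrix with rows $\Psi_iB$ has rank $p$, so it has a non-zero $p\times p$ minor $W$. This is a polynomial of degree at most $\mu d+O(1)$.

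Suppose that $\xi$ is not good. Then all derivatives at $\xi$ of order at most $d-\mu$ of the functions $\Psi_i\Y|_K$ lie in one subspace of $K^*$ of dimension less than $p$. The exterior product of these $p$ functions thus vanishes at $\xi$ to order greater than $d-\mu$. So does $W$, because the columns of $\Y^{-1}B$ are holomorphic with values in $K$. The number of such $\xi$ is at most $(\mu d+O(1))/(d-\mu)$, which is less than $\mu+1$ for large $d$.
\end{proof}

\subsection{The proof of Theorem~\ref{t:short}}
Restrict $d$ to an infinite sequence along which the set of good points and $\dim K_d$ are constant, and $K_d$ converges in the Grassmannian to a subspace $K_\infty\subset K$. This limit is stable, and $\dim K_\infty\le(\dim K)/R$ by Lemma~\ref{l:aux}. By Proposition~\ref{p:K}, the quantity
$$\dim(H_\xi\cap K)-\dim(H_\xi\cap K_\infty)$$
has average at least $2h/R$ over $\Xi$. It never exceeds $h$. By Lemmas~\ref{l:sumset} and~\ref{l:zero}, the points that are not good contribute at most $\mu h/\#\Xi\le h/(2R)$ to the average. So there is a good point $\xi$ at which the quantity is at least $3h/(2R)$. We fix this $\xi$. By Lemma~\ref{l:conc}(1), there is a subspace $L_0$ with
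$$L_0\subset H_\xi\cap K\cap T,\qquad L_0\cap K_\infty=0,\qquad\dim L_0\ge h/R .$$

Put $L=\widetilde H_\xi\cap K$. By~\eqref{e:hull}, it contains $L_0$ and has dimension at most $bh$. Since $\Y(\xi)L$ is defined over $\Q$, we can fix a basis of $L$ that $\Y(\xi)$ maps into $\Z^\mu$. Assumption (b), applied to each of the $m$ factors, gives a common denominator $q\le\rho^{\beta md}$ of the matrices $\Y^{(l)}(\xi)\Y(\xi)^{-1}/l!$ with $l\le d$. By Leibniz's rule, the linear forms
$$\psi=\frac q{l!}\,(\Phi\Y)^{(l)}(\xi)\qquad(\Phi\text{ admissible},\ 0\le l\le d)$$
take integer values on the fixed basis of $L$. Cauchy's inequality on the circle $|x-\xi|=1$ gives
\begin{equation}\label{e:psi}
\|\psi\|\le\rho^{(\beta m+5)d},\qquad\|\psi|_{L_0}\|\le\rho^{(\beta m+5)d-M}.
\end{equation}

As $\xi$ is good, some of these forms, say $\psi_1,\ldots,\psi_a$, induce a basis of the dual of $\overline L=L/(L\cap K_d)$. Their exterior product on $L$ is non-zero and has integer coordinates in a fixed basis. Hence
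\begin{equation}\label{e:lower}
\|\psi_1|_L\wedge\cdots\wedge\psi_a|_L\|\gg1 .
\end{equation}

The norm in~\eqref{e:lower} is the absolute value of the determinant of the $\psi_i$ on an orthonormal basis of $\overline L$, for the quotient norm. Since $L_0\cap K_\infty=0$ and $K_d\to K_\infty$, the unit sphere of $L_0$ stays at a distance bounded below from $K_d$. So $L_0$ injects into $\overline L$, and we can choose the orthonormal basis so that its first $\dim L_0$ members are images of vectors in $L_0$ of bounded norm. By~\eqref{e:psi}, the determinant is
$$\ll\rho^{\,a(\beta m+5)d-M\dim L_0}\le\rho^{\,dh\,(b(\beta m+5)-R^2)}\le\rho^{-d},$$
where the last step uses~\eqref{e:num}. As $d\to\infty$ this contradicts~\eqref{e:lower}, and Theorem~\ref{t:short} is proved. \qed

\section{Period relations in families}

\subsection{The proof of Theorem~\ref{t:main}}
We use the notation of Section~\ref{s:gm}. Constants now depend only on the family, on $j$, on the $w_i$ and on $\nu$. The assertion is trivial for $N<64$ once $C\ge3$. So we assume that $N\ge64$, and put $\rho=\lfloor N^{1/6}\rfloor$.

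Call $t_0\in\B_N$ \emph{suitable} if $\Delta_1(t_0)\ne0$ and $\Delta(t_0+xv/N)\ne0$ for all complex $x$ with $|x|\le2\rho^3$. The first condition fails for a proportion $O(1/N)$ of $\B_N$. If the second fails, then $\Delta(t_0)=O(N^{-1/2})$. The set $\B_N$ is covered by $O(\#\B_N/N)$ arithmetic progressions with difference $v/N$. Along each of them, $y\mapsto\Delta(t+yv)$ is a polynomial with a fixed non-zero leading coefficient. It can be $O(N^{-1/2})$ only within $O(N^{-\eta})$ of a root, where $\eta=1/(2\deg\Delta)$. Thus all but a proportion $O(N^{-\eta})$ of the points of $\B_N$ are suitable.

Fix a suitable $t_0$ and a branch of $P$ there. Let $r_0$ be the size of $P$, and put
$$Z(x)=P(t_0+xv/N)\,P(t_0)^{-1}.$$
For an $r_0\times r_0$ matrix $Z$, let $\iota(Z)$ be the column of all monomials of degree at most $D$ in its entries. Its length $r$ is at most $(D+1)^{r_0^2}$. We have $\iota(gZ)=\varpi(g)\iota(Z)$ for a representation $\varpi$ whose entries are integral polynomials of degree at most $D$. We shall apply Theorem~\ref{t:short} with
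$$Y(x)=\varpi(Z(x)),\qquad e=\iota(I).$$
For $\Sigma$ we take the zeros of $\Delta(t_0+xv/N)$. For $\Theta$ we take the $\Q$-span of the monomials of degree at most $D$ in the entries of $P(t_0)$ and $\theta$, so that $s=(D+1)^{r_0^2+\nu}$ is allowed.

The system satisfied by $Y$ is defined over $\Q(x)$ and has regular singularities by Proposition~\ref{p:gm}. Assumption (a) holds because $t_0$ is suitable. To check (b), let $t=t_0+\xi v/N$ with $1\le\xi\le\rho$. Then
$$Y(\xi+y)Y(\xi)^{-1}=\varpi\Big(\sum_{l\ge0}A_l(t)N^{-l}y^l\Big).$$
The coordinates of $t$ are bounded and have denominator dividing $N^{\max w_i}$. By Proposition~\ref{p:gm}, the matrices $A_l(t)N^{-l}$ with $l\le k$ have a common denominator $N^{O(k)}$. Its $D$th power is a common denominator for the coefficients of the left side up to order $k$. So (b) holds with $\beta=O(D)$.

Suppose that $t=t_0+\xi v/N$ is $(D,\theta)$-exceptional, and let $Q$ be as in Definition~\ref{d:exc}. There is a row $c$ with entries in $\Theta$ such that
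$$Q(ZP(t_0),\theta)=c\,\iota(Z)$$
for every matrix $Z$. Hence $cY(\xi)e=0$. By Zariski density, $Q(P(t)\gamma,\theta)\ne0$ for some monodromy matrix $\gamma$. By Lemma~\ref{l:line}, $\gamma$ comes from a loop on the line $t_0+\C v$. Then $\gamma'=\varpi(P(t_0)\gamma P(t_0)^{-1})$ is a monodromy matrix of $Y$, and $cY(\xi)\gamma'e\ne0$. Thus $\xi\in S$.

By Theorem~\ref{t:short}, at most $4r^2\rho^{1-1/m}+2m(\deg\Delta)^2$ of the $\rho$ points $t_0+\xi v/N$ are exceptional. Here $r$ and $m$ are bounded by fixed powers of $D$. Apart from a proportion $O(\rho/N)$ near the boundary, each point of $\B_N$ can be written in exactly $\rho$ ways as $t_0+\xi v/N$ with $t_0\in\B_N$ and $1\le\xi\le\rho$. Summing over $t_0$, we see that the proportion $p$ of exceptional points satisfies
$$p\ll N^{-\eta}+\frac\rho N+r^2\rho^{-1/m}+\frac m\rho .$$
So $p\le\kappa N^{-1/\kappa}$ with $\kappa=D^{C_2}$, for a constant $C_2$. Since $p\le1$, we conclude that
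$$p\le p^{1/\kappa}\le\kappa^{1/\kappa}N^{-1/\kappa^2}\le2N^{-D^{-2C_2}} .$$
This proves Theorem~\ref{t:main}. \qed

\subsection{Families with symplectic monodromy}
Suppose that $j$ is odd and that $G$ is the full symplectic group of a polarization. The bilinear relations take the form
$${}^{t}\!P(t)\,J_1\,P(t)=(2\pi i)^jJ_2,$$
where $J_1$ and $J_2$ are invertible alternating matrices over $\Q$. They place $P(t)$ on the $\Q$-variety
$$\mathcal R_t=\{Z:{}^{t}\!Z\,J_1\,Z\text{ is a non-zero multiple of }J_2\}.$$
For a fibre with maximal Mumford--Tate group, Grothendieck's conjecture asserts that every polynomial over $\Q$ that vanishes at $P(t)$ vanishes on $\mathcal R_t$.

\begin{corollary}\label{c:sp}
For all but at most $2N^{-D^{-C}}\#\B_N$ points $t\in\B_N\cap U$, every polynomial over $\Q$ of degree at most $D$ that vanishes at $P(t)$ vanishes on $\mathcal R_t$.
\end{corollary}

\begin{proof}
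If $t$ is not $D$-exceptional, such a polynomial vanishes on $P(t)G$. This coset is the set $\{Z:{}^{t}\!ZJ_1Z=\lambda J_2\}$ with $\lambda=(2\pi i)^j$. Applying $\Aut(\C)$, we may replace $\lambda$ by any transcendental number. The union of the resulting sets is Zariski dense in $\mathcal R_t$.
\end{proof}

The hypothesis holds for the smooth hypersurfaces of a given odd dimension and degree~\cite{beauville}. Here we take all weights equal to $1$, so that $\B_N$ parametrizes the equations with integer coefficients bounded by $N$. It also holds for the curves $y^2=x^{2g+1}+c_2x^{2g-1}+\cdots+c_{2g+1}$, by~\cite{acampo}. Here we give $c_i$ the weight $2i$, so that $\B_N$ parametrizes, up to isomorphism over $\Q$, the curves with integers $|c_i|\le N^{2i}$.

\section{Ratios of Petersson norms and special $L$-values}

\subsection{Periods of elliptic curves}
For $E\in\E(X)$, let $\gamma^\pm$ be non-zero elements of the $\pm1$ eigenspaces of complex conjugation on $H_1(E(\C),\Q)$. Put
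$$\omega_E^\pm=\int_{\gamma^\pm}\frac{dx}y,\qquad\eta_E^\pm=\int_{\gamma^\pm}\frac{x\,dx}y.$$
These four numbers form a period matrix of $E$.

We apply Theorem~\ref{t:main} to the family $y^2=x^3+t_1x+t_2$, for which $G=\SL_2$. Take the weights $(4,6)$ and $N=\lceil X^{1/12}\rceil$. The map $(A,B)\mapsto(AN^{-4},BN^{-6})$ embeds $\E(X)$ in $\B_N$ and preserves the isomorphism class over $\Q$. Both sets have size $\asymp X^{5/6}$. After enlarging $C$, we obtain, uniformly for $\theta\in\C^\nu$,
\begin{equation}\label{e:ell}
\#\{E\in\E(X):E\text{ is }(D,\theta)\text{-exceptional}\}\ll X^{-D^{-C}}\,\#\E(X).
\end{equation}

\begin{corollary}\label{c:ell}
Let $k\ge1$. There is a constant $C=C(k)$ such that, for all but a proportion $O_k(X^{-D^{-C}})$ of the tuples in $\E(X)^k$, the $3k+1$ numbers
$$\pi,\quad\omega_{E_i}^+,\ \omega_{E_i}^-,\ \eta_{E_i}^+\qquad(1\le i\le k)$$
are independent up to degree $D$.
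\end{corollary}

\begin{proof}
We use induction on $k$, starting from the transcendence of $\pi$. Fix $E_1,\ldots,E_{k-1}$ for which the conclusion holds, and let $\theta$ be the corresponding list of $3k-2$ numbers. By~\eqref{e:ell}, we may assume that $E_k$ is not $(D,\theta)$-exceptional. Suppose that $Q(\omega_{E_k}^+,\omega_{E_k}^-,\eta_{E_k}^+,\theta)=0$, where $Q$ is rational of degree at most $D$. This relation then holds for all $2\times2$ matrices having the same determinant as the period matrix of $E_k$. Three of the entries of such matrices range over a dense subset of $\C^3$. So every coefficient of $Q$ with respect to the first three variables vanishes at $\theta$. By the choice of $\theta$, we get $Q=0$.
\end{proof}

By Legendre's relation, $3k+1$ is the largest possible number of independent periods of $k$ elliptic curves.

\subsection{The proof of Theorem~\ref{t:pet}}
By the modularity theorem~\cite{bcdt}, there is a non-constant morphism $\varphi:X_0(N_E)\to E$ over $\Q$. It satisfies $\varphi^*(dx/y)=2\pi i\,c_Ef_E(z)\,dz$ with $c_E\in\Q^\times$. Hence
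$$4\pi^2c_E^2\int_{\Gamma_0(N_E)\backslash\mathbb H}|f_E(z)|^2\,dx\,dy$$
is $\deg\varphi$ times the covolume of the period lattice of $dx/y$. This covolume is a rational multiple of $i\omega_E^+\omega_E^-$, and the volume of the modular curve is a rational multiple of $\pi$. Therefore
\begin{equation}\label{e:pet}
\langle f_E,f_E\rangle\in\Q^\times\cdot i\pi^{-3}\omega_E^+\omega_E^- .
\end{equation}

Suppose that a non-zero polynomial over $\Q$ of degree at most $D$ vanishes at $\pi$ and the numbers $\langle f_{E_i},f_{E_i}\rangle$. Substitute~\eqref{e:pet} and multiply by $\pi^{3D}$. Distinct monomials remain distinct, so we get a non-zero polynomial over $\Q(i)$ of degree at most $4D$ that vanishes at $\pi$ and the $\omega_{E_i}^\pm$. Its product with the conjugate polynomial has rational coefficients and degree at most $8D$. Part (1) now follows from Corollary~\ref{c:ell}, after enlarging $C$.

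For part (2), take $\theta=ic\pi^{-3}$. If $c\langle f_E,f_E\rangle$ is algebraic of degree at most $D$, then $\theta\omega_E^+\omega_E^-$ is a root of a non-zero polynomial over $\Q$ of degree at most $D$. On a coset of $\SL_2(\C)$, the product of the two entries of a row takes every complex value. So this relation does not hold on the whole coset, and $E$ is $(3D,\theta)$-exceptional. The result follows from~\eqref{e:ell}. \qed

\subsection{Special values of the symmetric square}

\begin{corollary}\label{c:L}
Both parts of Theorem~\ref{t:pet} hold with $L(2,\mathrm{Sym}^2E)$ in place of $\langle f_E,f_E\rangle$. In particular, there is an absolute constant $c_0>0$ such that, for a proportion of $E\in\E(X)$ tending to $1$, the number $L(2,\mathrm{Sym}^2E)$ is not algebraic of degree at most $(\log X)^{c_0}$.
\end{corollary}

\begin{proof}
In our normalization, the Rankin--Selberg formula~\cite{shimura} gives
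$$L(2,\mathrm{Sym}^2E)\in\Q^\times\cdot\pi^4\langle f_E,f_E\rangle .$$
Substituting this multiplies the degree of a relation by at most $5$ in part (1), and changes $c$ to $c\pi^4$ in part (2). For the last assertion, take $D=\lfloor(\log X)^{1/(2C)}\rfloor$.
\end{proof}

\end{document}
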